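\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=22mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,bm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]

\newtheorem{thm}{Theorem}[section]
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\e}{\bm{e}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Zh}{\widehat{Z}}
\newcommand{\qb}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\ADO}{ADO}
\DeclareMathOperator{\tr}{tr}
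\DeclareMathOperator{\outf}{out}
\DeclareMathOperator{\inn}{in}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title[The radial limit conjecture for Dehn surgeries]{The Radial Limit Conjecture for Dehn Surgeries and the Roots of the Alexander Polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study radial limits of the GPPV $q$-series of the Dehn surgeries $S^3_{-p/s}(K)$, where $s/p$ is large and $K$ is any knot whose Gukov--Manolescu series is given by an inverted state sum. For $p=1$ we prove that these limits recover the Witten--Reshetikhin--Turaev invariants at all levels if and only if every root $\lambda$ of the Alexander polynomial satisfies $|\log|\lambda||<|\arg\lambda|$. We prove a twisted form of this criterion for the Costantino--Geer--Patureau-Mirand invariants. This establishes the radial limit conjectures of Gukov--Pei--Putrov--Vafa and of Costantino--Gukov--Putrov for infinitely many closed hyperbolic three-manifolds, and shows that the surgery formula violates them for infinitely many others.
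\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $K\subset S^3$ be a knot which is \emph{nice} in the sense of Park, meaning that its Gukov--Manolescu series is given by a convergent inverted state sum (see Section~\ref{sec:GM}). Knots which are closures of homogeneous braids are nice \cite{Park}. So are all fibered knots with at most $12$ crossings, and conjecturally all fibered knots \cite{OSSS}. Write $\Delta$ for the Alexander polynomial of $K$, normalized by $\Delta(x)=\Delta(1/x)$ and $\Delta(1)=1$. Let $p\geq1$ and $s\geq2$ be coprime integers, and let
\[
M=S^3_{-p/s}(K).
\]
When $s/p$ is large, the surgery formula of \cite{GM} attaches to each $\fs\in\mathrm{Spin}^c(M)$ a series $\Zh_\fs(M;q)$ which converges for $0<|q|<1$. It is the proposed extension to $M$ of the GPPV invariant of \cite{GPPV}.

We treat two quantum invariants together. Let $r\geq2$, and let $\omega\in H^1(M,\Q/2\Z)$ be either zero or \emph{admissible} (see Section~\ref{sec:CGP}; if $p$ is an odd prime, every non-zero class is admissible). If $\omega=0$, we write $Z_r(M,\omega)$ for the $\mathrm{SU}(2)$ Witten--Reshetikhin--Turaev (WRT) invariant \cite{RT} at $e^{2\pi i/r}$, normalized to be $1$ on $S^3$. If $\omega$ is admissible, we require $4\nmid r$ and write $Z_r(M,\omega)$ for the Costantino--Geer--Patureau-Mirand (CGPM) invariant \cite{CGP14}. Put $\e(z)=\exp(2\pi iz)$. With the constants $d_B\in\Q$ and $z_r(\omega,\fs)\in\bbC$ recalled in Section~\ref{sec:pre}, define for $\tau$ in the upper half-plane
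\begin{equation}\label{eq:Zr}
\Zh_r(M,\omega;\tau)\coloneqq\e(-d_B\tau)\sum_{\fs\in\mathrm{Spin}^c(M)}z_r(\omega,\fs)\,\Zh_\fs(M;\e(\tau+1/r)).
\end{equation}
For these series the radial limit conjecture takes the following form.

\begin{conj}[{\cite[Conjecture 2.1]{GPPV}, \cite[Conjecture 1.2]{CGuP}}]\label{conj}
For every $r$ as above, $\Zh_r(M,\omega;\tau)$ tends to $Z_r(M,\omega)$ as $\tau\in i\R_+$ tends to $0$.
\end{conj}

The case $\omega=0$ goes back to Lawrence and Zagier \cite{LZ}. It was proved for Seifert fibered homology spheres in \cite{AM} (see also \cite{AHLMSS}), and for negative definite plumbed manifolds by Murakami \cite{Mur}. The case $\omega\neq0$ was treated for certain $Y$-shaped plumbings in \cite{CGuP}, and for negative definite plumbed manifolds by Misteg\aa{}rd and Murakami \cite{MM}. All of these are graph manifolds, and the proofs use that $\Zh_\fs$ is a false theta function. For more general surgeries, \cite{CGuP} derives the conjecture from analytic hypotheses on the series of the link. For hyperbolic manifolds there are numerical experiments \cite{Chae}, and Wheeler \cite{Whe} found exponential growth, in place of a radial limit, for one surgery on the figure-eight knot. We know of no hyperbolic manifold for which either case of the conjecture has been proved.

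We show that for small slopes the conjecture is governed by the roots of $\Delta$. Let $m_K$ be the meridian of $K$, and set
\begin{equation}\label{eq:kappa}
\eta\coloneqq\e(\omega(m_K)),\qquad
\kappa(K,\eta)\coloneqq\max_{\Delta(\lambda)=0}\Bigl((\log|\lambda|)^2-(\arg(\lambda/\eta))^2\Bigr).
\end{equation}
Here $\arg$ takes values in $(-\pi,\pi]$, and $\kappa=-\infty$ if $\Delta=1$.

\begin{thm}\label{thm:main}
Fix a nice knot $K$ and a root of unity $\eta$ with $\Delta(\eta)\neq0$, and consider the pairs $(M,\omega)$ as above with $\e(\omega(m_K))=\eta$. Then $\kappa(K,\eta)\neq0$, and the following holds.
\begin{enumerate}
\item If $\kappa(K,\eta)<0$, there is a number $a_0=a_0(K,\eta)$ such that Conjecture~\ref{conj} is true for $(M,\omega)$ whenever $s/p\geq a_0$.
\item Suppose that $\kappa(K,\eta)>0$. Fix an odd $p$, and assume either that $\eta=1$ or that $\eta^2$ is not a quotient of two roots of $\Delta$. Then for every sufficiently large prime $r$,
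\begin{equation}\label{eq:growth}
\lim_{s\to\infty}\ \limsup_{\tau\in i\R_+,\ \tau\to0}\ \frac{8\pi r^2s|\tau|}{p}\,\log\bigl|\Zh_r(M,\omega;\tau)\bigr|=\kappa(K,\eta).
\end{equation}
In particular, Conjecture~\ref{conj} is false for $(M,\omega)$ for all sufficiently large $s$.
\end{enumerate}
\end{thm}

Thus, for $s$ large, the homology sphere $S^3_{-1/s}(K)$ satisfies Conjecture~\ref{conj} if and only if $|\log|\lambda||<|\arg\lambda|$ for every root $\lambda$ of $\Delta$. Both alternatives occur among the simplest hyperbolic knots.

\begin{cor}\label{cor:hyp}
In each of the following cases, $M$ is hyperbolic and the assertion holds for all sufficiently large $s$ prime to $p$.
\begin{enumerate}
\item If $K=6_3$ and $p\in\{1,3\}$, then Conjecture~\ref{conj} is true for every $\omega$.
\item If $K=4_1$ and $p$ is $1$ or an odd prime, then Conjecture~\ref{conj} is true if and only if $|\arg\eta|>\log\frac{3+\sqrt5}{2}$. It is therefore true for every $\omega\neq0$ when $p\in\{3,5\}$. It is false for $\omega=0$, and also for $p=7$ and $\eta=\e(\pm1/7)$.
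\end{enumerate}
\end{cor}

As in \cite{MM}, we write \eqref{eq:Zr} as the Gaussian integral of a generating function. For a plumbed manifold that function is rational. Here it is a formal series of rational functions with poles of growing order. We truncate this series near its least term, and control the error by estimates whose exponential rates do not depend on $r$. This uniformity is what allows a single manifold to satisfy the conjecture at all levels.

\subsection{Integral Representation}
Put
\[
a\coloneqq s/p,\qquad t\coloneqq-2\pi ir^2\tau,
\]
so that $\Re t>0$. In Section~\ref{sec:gen} we write $\Zh_r(M,\omega;\tau)=\sum_mh_m(t)\,e^{-atm^2/4r^2}$, where the $h_m$ are entire functions built from Gauss sums and the coefficients of the Gukov--Manolescu series. Define functions $G_k$ by the formal expansion
\begin{equation}\label{eq:Gk}
\sum_mh_m(t)\,e^{-mu/2r}=\sum_{k\geq0}G_k(u)\,t^k .
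\end{equation}
We shall see that each $G_k$ extends meromorphically to $\bbC$, with poles in
\begin{equation}\label{eq:poles}
\cP_\eta\coloneqq\{u\in\bbC:\Delta(\eta e^{-u})\,\Delta(\eta^{-1}e^{-u})=0\},
\end{equation}
and that $G_0(0)=Z_r(M,\omega)$ if $\Delta(\eta)\neq0$. For $\rho>0$ and $l\geq0$ set
\[
G^\rho(u,t)\coloneqq\sum_{0\leq k\leq\rho/|t|}G_k(u)\,t^k,\qquad
\Zh_{\omega,r,l}\coloneqq\sum_{j+k=l}\frac{(-a)^j}{j!}\,G_k^{(2j)}(0).
\]

\begin{thm}\label{thm:integral}
Suppose that $\Delta(\eta)\neq0$, and let $0\leq\theta<\pi/2$. There are constants $c,\rho_0>0$ depending only on $(K,\eta,\theta)$, and for each $\rho\in(0,\rho_0]$ a constant $a_0$ depending only on $(K,\theta,\rho)$, with the following property. If $a\geq a_0$, then for every $r$, as $t\to0$ with $|\arg t|\leq\theta$,
\begin{equation}\label{eq:integral}
\Zh_r(M,\omega;\tau)=\frac{1}{i\sqrt{4\pi at}}\int_{c-i\infty}^{c+i\infty}e^{u^2/4at}\,G^\rho(u,t)\,du+O\bigl(e^{-\rho/2|t|}\bigr),
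\end{equation}
and
\begin{equation}\label{eq:expansion}
\Zh_r(M,\omega;\tau)-\sqrt{\frac{\pi}{at}}\sum_{\substack{u_0\in\cP_\eta\\|\arg u_0|\leq\frac\pi4+\frac\theta2}}\Res_{u=u_0}e^{u^2/4at}G^\rho(u,t)\ \sim\ Z_r(M,\omega)+\sum_{l=1}^\infty\Zh_{\omega,r,l}\,t^l .
\end{equation}
\end{thm}

The sum of residues is finite. So for either sign of $\kappa$, the invariant $Z_r(M,\omega)$ is the radial limit once finitely many terms, indexed by logarithms of twisted roots of $\Delta$, have been subtracted. For homology spheres the argument works at all roots of unity, and gives a hyperbolic counterpart of the theorem of Lawrence and Zagier.

\begin{cor}\label{cor:LZ}
If $\kappa(K,1)<0$ and $s$ is sufficiently large, then at every root of unity $\zeta\neq1$ the radial limit of $\Zh(S^3_{-1/s}(K);q)/(2(q^{1/2}-q^{-1/2}))$ exists and equals the WRT invariant of $S^3_{-1/s}(K)$ at $\zeta$.
\end{cor}

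\begin{rem}\label{rem:scope}
We comment on the scope of these results.
\begin{itemize}
\item In \cite{MM} the conjecture is formulated for all closed sectors $|\arg t|\leq\theta<\pi/2$. If $\Delta(\eta)\neq0$ and all roots of $\Delta$ lie on the unit circle, Theorem~\ref{thm:integral} gives the limit in any prescribed sector once $s/p$ is large. If some root lies off the unit circle, and $p$ and $\eta$ are as in Theorem~\ref{thm:main}(2), the statement for all sectors fails for large $s$, even when $\kappa<0$. This is proved at the end of Section~\ref{sec:converse}.
\item The series $\Zh_\fs(M;q)$ is defined by the surgery presentation. Its independence of the presentation is part of \cite[Conjecture 1.7]{GM}, and is neither used nor claimed here.
\item In Theorem~\ref{thm:main}(2) the size of $s$ needed depends on $r$. We therefore do not exclude that the limit exists for infinitely many $r$, which is the weaker requirement of \cite[Conjecture 3.1]{GM}.
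\item Squares of logarithms of roots of $\Delta$ also govern Chern--Simons values of surgeries of small slope, as observed in \cite{CDGG}. This suggests that the residues in \eqref{eq:expansion} are contributions of flat $\mathrm{SL}(2,\bbC)$ connections. Our proofs do not use this interpretation.
\end{itemize}
\end{rem}

\subsection{Organization}
Section~\ref{sec:pre} defines the invariants, and Section~\ref{sec:tools} collects the analytic tools. The proofs are in Section~\ref{sec:proofs}. In Sections~\ref{sec:circ} and~\ref{sec:roots} we expand the Gukov--Manolescu series at roots of unity, with uniform estimates. In Section~\ref{sec:gen} we deduce the properties of the functions $G_k$. Theorem~\ref{thm:integral} and the first part of Theorem~\ref{thm:main} are proved in Section~\ref{sec:int}, and the second part in Section~\ref{sec:converse}.

\section{Quantum Invariants}\label{sec:pre}

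For $k\in\Z$ define $(z;q)_k$ by $(z;q)_0=1$ and $(z;q)_{k+1}=(1-q^kz)(z;q)_k$. For $n\in\Z$ and $k\geq0$ put $(q)_k=(q;q)_k$ and $\qb nk=(q^n;q^{-1})_k/(q)_k$. Put $\xi=e^{\pi i/r}$ and $\xi^z=e^{\pi iz/r}$.

\subsection{The Gukov--Manolescu Series}\label{sec:GM}
We follow \cite{Park} and \cite[Section 2.1]{OSSS}. Present $K$ as the closure of a braid with $b$ strands and writhe $w$, and put $w_0=(w-b+1)/2\in\Z$. The crossings cut the closed diagram into \emph{segments}. An \emph{inversion datum} gives each segment a sign, subject to the following rule. At each crossing, either both strands keep their signs, or the over-strand passes from $-$ to $+$ and the under-strand from $+$ to $-$. In the second case we call the crossing a \emph{jump}.

A \emph{state} $\sigma$ labels the $+$ segments by non-negative integers and the $-$ segments by negative integers. At a crossing, let $i,i'$ be the incoming and outgoing labels of the over-strand, and $j,j'$ those of the under-strand. We require
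\[
k\coloneqq i-i'=j'-j,
\]
and $k\geq0$ unless the crossing is a jump. Let $\sigma_1,\dots,\sigma_b$ be the labels at the bottom of the braid. We also require $\sigma_1\in\{0,-1\}$. Define
\begin{equation}\label{eq:W}
R(x,q)\coloneqq q^{i'j}(qx)^j\qb ik(q^{j+1}x;q)_k,\qquad
W(\sigma)\coloneqq(qx)^{w_0}q^{-\sigma_2-\dots-\sigma_b}\prod_{\text{crossings}}R(x^{\pm1},q^{\pm1}).
\end{equation}
Here $\qb ik$ is read as $\qb i{i'}$ at a jump, the sign $\pm$ is the sign of the crossing, and $W(\sigma)$ is expanded at $x=0$. The $R$-matrices of \cite{OSSS} contain two further factors. The first is $(qx)^{\pm1/2}$, which we have absorbed in $(qx)^{w_0}$. The second is $(qx)^{n/2}$, where $n$ is the increase of the label in the right-hand position. These increases sum to zero around a closed braid, so the weights $W(\sigma)$ agree.

\begin{dfn}
The knot $K$ is \emph{nice} if, for some braid and inversion datum, the lowest $x$-degree of $W(\sigma)$ is always non-negative and takes each value only finitely often. In this case
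\[
J(x,q)\coloneqq\pm\sum_\sigma W(\sigma)=\sum_{n\geq0}f_n(q)\,x^n\in\Z[q^{\pm1}][[x]],
\]
with the overall sign specified in \cite{Park}, and the Gukov--Manolescu series is $(x^{1/2}-x^{-1/2})J(x,q)$.
\end{dfn}

Park proved that $J(x,e^h)$ is the Melvin--Morton--Rozansky expansion of the colored Jones polynomials of $K$ (\cite[Theorems 1 and 2]{Park}; see also \cite{OSSS}). We use only the leading order,
\begin{equation}\label{eq:MMR}
J(x,1)=1/\Delta(x).
\end{equation}
Define $g_m(q)$ for odd $m\geq-1$ by
\begin{equation}\label{eq:gm}
(z-z^{-1})J(z^2,q)=\sum_mg_m(q)\,z^m .
\end{equation}
Sums over $m$ always run over the odd integers $m\geq-1$.

Let $\zeta$ be a primitive $r$-th root of unity. The Akutsu--Deguchi--Ohtsuki polynomial \cite{ADO} is
\begin{equation}\label{eq:ADO}
\ADO_\zeta(x)=x^{-rw_0}\sum_\sigma W(\sigma)\big|_{q=\zeta},
\end{equation}
where now all signs are $+$, all labels lie in $\{0,\dots,r-1\}$, and $\sigma_1$ has any fixed value in this set. For $\zeta=\xi^2$, the number $\ADO_\zeta(\xi^{-2\alpha})$ is the scalar by which the zero-framed long knot acts on the module $V_\alpha$ of \cite{CGP14}. Indeed, \eqref{eq:W} is the state sum of the Verma module of highest weight $\alpha+r-1$, and $V_\alpha$ is its $r$-dimensional quotient. The factor $x^{-rw_0}$ accounts for the change of pivotal element in the $b-1$ closing strands and in the framing correction. We use two known facts \cite{CGP15,Wil,BH}. First, $\ADO_\zeta(x)=\ADO_\zeta(1/x)$. Second, for $0<n<r$ the number $\ADO_\zeta(\zeta^n)$ is the value at $\zeta$ of the normalized colored Jones polynomial for the $n$-dimensional representation.

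\subsection{The GPPV Series}
Write $p/s=\beta_1-1/(\beta_2-\dots-1/\beta_N)$ with $\beta_1\geq1$ and $\beta_2,\dots,\beta_N\geq2$. Then $N\geq2$. The manifold $M$ is the surgery on a linear chain of $N$ circles with framings $-\beta_v$, with $K$ tied into the first circle. The linking matrix $B$ is tridiagonal, with $B_{vv}=-\beta_v$ and $B_{v,v+1}=1$. It is negative definite and $|\det B|=p$.

Define $p_0=0$, $p_1=1$ and $p_{v+1}=\beta_vp_v-p_{v-1}$. Then $1=p_1\leq\dots\leq p_N\leq p_{N+1}=p$, and consecutive terms are coprime. Put
\[
d_B\coloneqq-(3N+\tr B)/4,\qquad Q(\ell)\coloneqq-\ell^TB^{-1}\ell/4,\qquad\ell(m,\varepsilon)\coloneqq(m,0,\dots,0,\varepsilon)\quad(\varepsilon=\pm1).
\]
Cramer's rule gives
\begin{equation}\label{eq:Q}
Q(\ell(m,\varepsilon))=\frac{sm^2+2\varepsilon m+p_N}{4p}.
\end{equation}
As for plumbed manifolds, we identify $\mathrm{Spin}^c(M)$ with $(\ell(1,1)+2\Z^N)/2B\Z^N$.

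\begin{dfn}\label{def:Zhat}
Define $F_\ell(q)$ and $\Zh_\fs(M;q)$ by
\begin{gather*}
\sum_\ell F_\ell(q)z^\ell\coloneqq\tfrac12(z_1-z_1^{-1})(z_N-z_N^{-1})\bigl(J(z_1^2,q)+J(z_1^{-2},q)\bigr)=\sum_m\sum_{\nu,\varepsilon=\pm1}\frac\varepsilon2\,g_m(q)\,z^{\nu\ell(m,\varepsilon)},\\
\Zh_\fs(M;q)\coloneqq q^{d_B}\sum_{\ell\in\fs}F_\ell(q)\,q^{Q(\ell)}.
\end{gather*}
\end{dfn}

This is the surgery formula of \cite[Theorem 1.2 and Conjecture 1.7]{GM}, normalized so that the unknot gives the GPPV invariant of the linear plumbing. Convergence for large $s/p$ is shown in Section~\ref{sec:circ}.

\subsection{The CGPM and WRT Invariants}\label{sec:CGP}
The meridian of the $v$-th circle is homologous to $p_vm_K$. Let $\omega_v\in\Q$ be a lift of the value of $\omega$ on it. We call $\omega$ \emph{admissible} if no $\omega_v$ is an integer. This says that the surgery presentation is computable in the sense of \cite{CGP14}, and it is also the standing assumption in \cite{MM}. If $p$ is an odd prime, then $1\leq p_v<p$ for $v\leq N$, so every $\omega\neq0$ is admissible. Put
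\[
I_0\coloneqq(\Z/2r\Z)^N,\qquad I_\omega\coloneqq(\omega_v)_v+\{1-r,3-r,\dots,r-1\}^N\quad\text{for admissible }\omega .
\]
Note that $\xi^{2r\alpha_1}=\eta$ for $\alpha\in I_\omega$. There is a constant $c_{\omega,r}\neq0$, independent of $K$, such that
\begin{equation}\label{eq:surgery}
Z_r(M,\omega)=c_{\omega,r}\sum_{\alpha\in I_\omega}\xi^{\alpha^TB\alpha/2}(\xi^{\alpha_1}-\xi^{-\alpha_1})(\xi^{\alpha_N}-\xi^{-\alpha_N})\ADO_{\xi^2}(\xi^{2\alpha_1}).
\end{equation}
For the unknot this is the formula for plumbed manifolds, found in \cite[Section 3.1]{CGuP} for admissible $\omega$ and in \cite[Appendix A]{GPPV} for $\omega=0$. In the latter case
\[
c_{0,r}=\frac{\e(N/8+d_B/r)}{2(\xi-\xi^{-1})(2r)^{N/2}}.
\]
Tying $K$ into the first circle multiplies each colored link invariant by the last factor of \eqref{eq:surgery}. For $\omega=0$ one usually omits the terms in which $r$ divides some $\alpha_v$. These terms contribute nothing here. They vanish if $v\in\{1,N\}$, and otherwise they cancel under the change of sign of $\alpha_{v+1},\dots,\alpha_N$, for the least such $v$.

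\subsection{Constants}
For $\ell\in\ell(1,1)+2\Z^N$, the coefficients of \cite{GPPV} are
\[
z_r(0,[\ell])\coloneqq\frac{1}{2(\xi-\xi^{-1})\sqrt p}\sum_{n\in\Z^N/B\Z^N}\e(-r\,n^TB^{-1}n-n^TB^{-1}\ell).
\]
For admissible $\omega$, the coefficient $z_r(\omega,\fs)$ is the one called $c^{\mathrm{CGP}}_{\omega,\fs}$ in \cite{CGuP}. It is the product of the Reidemeister torsion of $(M,\omega)$ and an expression in $\omega$, the linking form, its quadratic refinements and the Rokhlin invariant modulo $4$. All that we need is the identity
\begin{equation}\label{eq:recip}
z_r(\omega,[\ell])\,\e\Bigl(\frac{d_B+Q(\ell)}{r}\Bigr)=\Delta(\eta)\,c_{\omega,r}\,\cC_\ell,\qquad
\cC_\ell\coloneqq\sum_{\alpha\in I_\omega}\xi^{\alpha^TB\alpha/2+\alpha^T\ell}.
\end{equation}
For $\omega=0$ this is Gauss reciprocity \cite[Theorem 1]{DT}. For admissible $\omega$ and the unknot it is the finite computation of \cite[Section 3]{CGuP}, see also \cite[Section 4.1]{MM}. Tying in $K$ multiplies the torsion by $\Delta(\eta)$ \cite{Tur}, and leaves the other ingredients unchanged because they are determined by $B$. This gives \eqref{eq:recip} in general. Since $F_\ell=F_{-\ell}$, the choice of sign of $\ell$ in these conventions does not affect \eqref{eq:Zr}.

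\section{Basic Tools from Asymptotic Analysis}\label{sec:tools}

We write $\phi(t)\sim\sum_l\phi_lt^l$ if $\phi(t)=\sum_{l<n}\phi_lt^l+O(t^n)$ for every $n$, as $t\to0$ in the given sector. Square roots are principal. We use two classical integrals. For $\Re z>0$ and $\mu,c\in\R$,
\begin{equation}\label{eq:gauss}
\frac{1}{i\sqrt{4\pi z}}\int_{c-i\infty}^{c+i\infty}e^{u^2/4z-\mu u}\,du=e^{-z\mu^2}.
\end{equation}
For $\mu>0$, $|\varphi|<\pi/2$ and $\Re(e^{-i\varphi}X)>0$,
\begin{equation}\label{eq:laplace}
\int_0^{e^{-i\varphi}\infty}e^{-\mu^2/4T-TX}\,\frac{dT}{\sqrt T}=\sqrt{\frac\pi X}\,e^{-\mu\sqrt X}.
\end{equation}

Let $(\cV,\cE)$ be a finite directed graph, with loops and multiple edges allowed. For $n\in\Z_{\geq0}^\cE$, let $\outf(n),\inn(n)\in\Z_{\geq0}^\cV$ record the sums of the $n_e$ over the edges leaving and entering each vertex. We write $|\cdot|$ for the sum of the entries of a vector. Given variables $Y=(Y_e)_{e\in\cE}$, let $P(Y)$ be the $\cV\times\cV$ matrix with entries $P(Y)_{vv'}=\sum_{e\colon v\to v'}Y_e$. The next lemma is Wick's formula. For $\gamma=\gamma'=0$ it is MacMahon's master theorem.

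\begin{lem}\label{lem:wick}
Let $\gamma,\gamma'\in\Z_{\geq0}^\cV$ with $|\gamma|=|\gamma'|$. Then
\[
\sum_{\substack{n\in\Z_{\geq0}^\cE\\\outf(n)+\gamma=\inn(n)+\gamma'}}\ \prod_v(\outf_v(n)+\gamma_v)!\ \prod_e\frac{Y_e^{n_e}}{n_e!}=\frac{\Pi(Y)}{\det(1-P(Y))^{|\gamma|+1}},
\]
where $\Pi$ is a polynomial of degree at most $|\gamma||\cV|$, and $\Pi=1$ if $\gamma=0$.
\end{lem}

\begin{proof}
For small $Y$, expansion of the exponential shows that the left side equals
\[
\pi^{-|\cV|}\int_{\bbC^\cV}z^\gamma\bar z^{\gamma'}\exp\bigl(-z^T(1-P(Y))\bar z\bigr)\,dz .
\]
This Gaussian integral is $\det(1-P(Y))^{-1}$ times a sum of products of $|\gamma|$ entries of $(1-P(Y))^{-1}$.
\end{proof}

\begin{lem}\label{lem:qfact}
Let $\zeta$ be a primitive $r$-th root of unity, $r\geq1$, and let $q=\zeta e^{-t/r^2}$.
\begin{enumerate}
\item For $0\leq\bar n<r$ there are polynomials $\pi_k$ of degree at most $k+1$ such that, for all $n'\geq0$, we have in $\bbC[[t]]$
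\[
(q)_{rn'+\bar n}=(\zeta;\zeta)_{\bar n}\;t^{n'}\,n'!\,\exp\Bigl(\sum_{k\geq1}\pi_k(n')t^k\Bigr).
\]
\item There is a constant $A$, depending on $\zeta$, such that for all $t\in\bbC$ and $0\leq k\leq n$,
\[
\Bigl|\qb nk\Bigr|\leq A\exp\bigl(2n/r+2|t|n^2/r^2\bigr).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The leading term of $1-q^j$ is $jt/r^2$ if $r\mid j$, and $1-\zeta^j$ otherwise. Since $(\zeta;\zeta)_{r-1}=r$, the product of the leading terms is $(\zeta;\zeta)_{\bar n}t^{n'}n'!$. After dividing $1-q^j$ by its leading term, the logarithm is a power series in $jt$ whose coefficients depend only on $j$ modulo $r$. The sum of $j^k$ over those $1\leq j\leq rn'+\bar n$ in a given residue class is a polynomial in $n'$ of degree $k+1$.

(2) At $t=0$ the polynomial $\prod_{j=0}^{r-1}(1+q^jz)$ equals $1-(-z)^r$. Hence there is $t_0>0$ such that, for $|t|\leq t_0$, the absolute values of its coefficients have sum at most $3$. For such $t$ and $|z|=1$, divide the factors of $\prod_{j=0}^{n-1}(1+q^jz)$ into blocks of length $r$ and a remainder. Since $|q^j|\leq e^{|t|n/r^2}$, the product is at most $2^r3^{n/r}e^{|t|n^2/r^2}$ in absolute value. Its coefficient of $z^k$ is $q^{k(k-1)/2}\qb nk$, so Cauchy's estimate gives the claim. For $|t|\geq t_0$, combine the trivial bound $2^ne^{|t|n^2/r^2}$ with $2^n\leq Ae^{t_0n^2/r^2}$.
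\end{proof}

\section{Proofs}\label{sec:proofs}

Fix a braid and an inversion datum exhibiting $K$ as nice. The letters $C$ and $C_0$ denote positive constants depending only on these data. The letter $A$ denotes a constant which may also depend on the root of unity $\zeta$. The values of $C$ and $A$ may change from line to line.

\subsection{The State Sum as a Sum over Circulations}\label{sec:circ}
A \emph{circulation} on a directed graph $(\cV,\cE)$ is a vector $n\in\Z_{\geq0}^\cE$ with $\outf(n)=\inn(n)$. We then write $n_v=\outf_v(n)$. Put $\vartheta(k)=(-1)^kq^{k(k-1)/2}$. The following is a version at generic $q$ of the random walk description in \cite{Park}.

\begin{prop}\label{prop:circ}
There exist a finite directed graph $(\cV,\cE)$, a sign $\epsilon$, an integer $d\geq0$, integral linear forms $L,\Lambda$ on $\Z^\cE$, and an integral polynomial $\Theta$ of degree at most two, such that
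\begin{equation}\label{eq:circ}
J(x,q)=\epsilon x^d\sum_{n\ \mathrm{circulation}}\vartheta(\Lambda(n))\,q^{\Theta(n)}x^{L(n)}\,\frac{\prod_v(q)_{n_v}}{\prod_e(q)_{n_e}},
\end{equation}
and $|n|\leq CL(n)$ for every circulation $n$.
\end{prop}

\begin{proof}
For all $k\in\Z$ we have
\begin{equation}\label{eq:poch}
(z;q)_k=\sum_{l\geq0}\vartheta(l)\qb klz^l,\qquad(z^{-1};q^{-1})_k=\vartheta(k)^{-1}z^{-k}(z;q)_k .
\end{equation}
Apply these with $z=q^{j+1}x$. This expands $W(\sigma)$ into monomials in $x$, indexed by a choice of $l\geq0$ at each crossing, with $l\leq k$ unless the crossing is a jump. Call $(\sigma,l)$ a \emph{term}. Its degree is the lowest degree of $W(\sigma)$ plus the sum of the $l$, so only finitely many terms have degree below any given bound. Put $l'=k-l$.

We form a labelled bipartite graph. Each crossing gives a black vertex with half-edges labelled $-1-i,\ i',\ l,\ l'$, and a white vertex with half-edges labelled $-1-j',\ j,\ l,\ l'$. Join the two half-edges labelled $l$, and likewise for $l'$. Each segment accounts for two of the remaining half-edges. If these lie at vertices of different colors, they have the same label and we join them. Otherwise their labels sum to $-1$, and we join both to a new bivalent vertex of the other color.

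The conditions $k=i-i'=j'-j$ now say that the labels at every vertex sum to $-1$. The inversion datum prescribes which labels are negative, with $l'<0$ exactly at the jumps. Inspection of the two kinds of crossing shows that each vertex has exactly one negative edge. Conversely, every labelling with these signs and sums, and with the prescribed $\sigma_1$, comes from a unique term.

Orient the non-negative edges from black to white, and contract the negative edges. The labellings become the circulations $n$ on the resulting directed graph, and the edge contracted to $v$ has label $-1-n_v$. The condition on $\sigma_1$ says that $n$ vanishes on certain edges, which we delete. This defines $(\cV,\cE)$. All labels are integral affine functions of $n$.

Write $\doteq$ for equality up to a factor $\pm\vartheta(\Lambda(n))q^{\Theta(n)}$, with $\Lambda$ and $\Theta$ as in the statement. Such factors form a group which contains $\vartheta$ of every integral affine function, because $\vartheta(k+k')=\vartheta(k)\vartheta(k')q^{kk'}$ and $\vartheta(k)^2=q^{k(k-1)}$. Replacing $q$ by $q^{-1}$ in a binomial coefficient changes it by such a factor. Moreover $\qb ik=\vartheta(k)^{-1}q^{ik}\qb{k-i-1}{k}$. Hence the product of the two binomial coefficients at a crossing is
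\[
\doteq\frac{(q)_i}{(q)_{i'}(q)_l(q)_{l'}},\qquad
\doteq\frac{(q)_{-1-i'}}{(q)_{-1-i}(q)_l(q)_{l'}},\qquad\text{or}\qquad
\doteq\frac{(q)_{-1-l'}}{(q)_{-1-i}(q)_{i'}(q)_l},
\]
according as the negative label at the black vertex is $-1-i$, $i'$ or $l'$. In each case this is $(q)_{n_v}$ divided by the product of the $(q)_{n_e}$ over the edges leaving $v$. At a bivalent black vertex that quotient is $1$. All other factors of a term are powers of $x$ with affine exponent, or are $\doteq1$. This proves \eqref{eq:circ}.

If $L(n)\leq0$ for a circulation $n\neq0$, its multiples would give infinitely many terms of degree at most $d$. Thus $L\geq1$ on simple cycles. Every circulation is a sum of simple cycles, so $|n|\leq|\cE|L(n)$.
\end{proof}

It follows from \eqref{eq:circ} that $|f_n(q)|\leq e^{C(n+1)}|q|^{-C(n+1)^2}$ for $0<|q|\leq1$. By \eqref{eq:Q}, the series $\Zh_\fs(M;q)$ therefore converges for $0<|q|<1$ once $a>C$.

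Let $L_e,\Lambda_e$ be the coefficients of $L,\Lambda$, and let $D(x)$ be the value of $\det(1-P(Y))$ at $Y_e=(-1)^{\Lambda_e}x^{L_e}$. The exponent vector of each monomial of this determinant is a circulation, so $D\in\Z[x]$ and $D(0)=1$. Lemma~\ref{lem:wick} gives $J(x,1)=\epsilon x^d/D(x)$. By \eqref{eq:MMR},
\begin{equation}\label{eq:D}
D(x)=\epsilon x^d\Delta(x).
\end{equation}
In particular $D$ is monic of degree $2d$, and its roots are algebraic units.

\subsection{Expansion at Roots of Unity}\label{sec:roots}

\begin{prop}\label{prop:roots}
Let $\zeta$ be a primitive $r$-th root of unity, and write $f_n(\zeta e^{-t/r^2})=\sum_kf_{n,k}t^k$.
\begin{enumerate}
\item For all $t\in\bbC$ we have $|f_n(\zeta e^{-t/r^2})|\leq A\exp\bigl(Cn/r+C|t|(n+1)^2/r^2\bigr)$.
\item The series $D(x^r)^{2k+1}\sum_nf_{n,k}x^n$ is a polynomial of degree at most $Cr(k+1)$.
\item $J(x,\zeta)=\ADO_\zeta(x)/\Delta(x^r)$.
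\end{enumerate}
\end{prop}

For $\zeta=1$ the rationality in (2) is Rozansky's theorem \cite{Roz}, and we follow his idea of differentiating a Gaussian sum. Garoufalidis and Wheeler \cite{GW} obtain rational expansions of the colored Jones polynomial at all roots of unity. Part (3) was conjectured in \cite{GHNPPS}, and its analogue for Habiro's series is a theorem of Willetts \cite{Wil}. The point for us is the dependence on $r$ in (1) and (2).

\begin{proof}
(1) The terms of degree $n$ in \eqref{eq:circ} come from circulations with entries at most $Cn$. Their number is polynomially bounded in $n$, hence at most $Ae^{n/r}$. Up to sign, each is a product of at most $|\cE|$ binomial coefficients and a power $q^j$ with $|j|\leq C(n+1)^2$. Now apply Lemma~\ref{lem:qfact}(2).

(2) Write a circulation as $n=rn'+\bar n$ with $0\leq\bar n_e<r$, and write $n_v=rn'_v+\bar n_v$ with $0\leq\bar n_v<r$. Then
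\[
\outf_v(\bar n)=r\gamma_v+\bar n_v,\qquad\inn_v(\bar n)=r\gamma'_v+\bar n_v,
\]
where $\gamma,\gamma'\in\Z_{\geq0}^\cV$ depend only on $\bar n$ and satisfy $|\gamma|=|\gamma'|$. Fix $\bar n$. A vector $n'\in\Z_{\geq0}^\cE$ gives a circulation $rn'+\bar n$ exactly when $\outf(n')+\gamma=\inn(n')+\gamma'$, and this common value is $(n'_v)_v$.

At $q=\zeta$ we have $\vartheta(k+r)=-\vartheta(k)$. Together with Lemma~\ref{lem:qfact}(1), this shows that the summand of \eqref{eq:circ} at $q=\zeta e^{-t/r^2}$ is
\begin{equation}\label{eq:split}
\mathrm{const}\cdot x^{L(\bar n)}\,t^{|\gamma|}\;\prod_vn'_v!\,\prod_e\frac{Y_e^{n'_e}}{n'_e!}\;\exp\Bigl(\sum_{j\geq1}\tilde\pi_j(n')t^j\Bigr),\qquad Y_e=(-1)^{\Lambda_e}x^{rL_e}.
\end{equation}
Here the constant and the polynomials $\tilde\pi_j$ depend on $\bar n$, and $\deg\tilde\pi_j\leq j+1\leq2j$. The coefficient of $t^k$ in \eqref{eq:split} vanishes unless $|\gamma|\leq k$. In that case the exponential contributes a polynomial in $n'$ of degree at most $2(k-|\gamma|)$.

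The sum over $n'$ is therefore obtained from the function in Lemma~\ref{lem:wick} by applying a polynomial of that degree in the operators $Y_e\partial/\partial Y_e$. Each operator raises the power of the determinant by one, and the degree of the numerator by at most $|\cV|$. The result is a polynomial of degree at most $2k|\cV|$ divided by $\det(1-P(Y))^{2k+1}$. The substitution for $Y$ in \eqref{eq:split} is legitimate, because each power of $x$ receives finitely many contributions. Since $|L(\bar n)|\leq Cr$, summing over $\bar n$ shows that the series in (2) is a Laurent polynomial of degree at most $Cr(k+1)$. It has no negative powers, being a power series.

(3) For $k=0$ only $\gamma=\gamma'=0$ contributes, that is, only the circulations $\bar n$ whose flow through every vertex is less than $r$. Thus $J(x,\zeta)=\Sigma_\zeta(x)/D(x^r)$, where $\Sigma_\zeta$ is the part of \eqref{eq:circ} coming from these circulations, evaluated at $q=\zeta$.

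Return to the bipartite graph, and add $r$ to each negative label. This identifies these circulations with the labellings by non-negative integers which sum to $r-1$ at each vertex and for which $\sigma_1$ has its fixed value $0$ or $r-1$. Reading $r-1-i$ for $-1-i$, and likewise for $j'$, these labellings are exactly the terms of \eqref{eq:ADO}.

We compare the weights at $q=\zeta$. The binomial coefficients are unchanged, because their lower entries lie in $[0,r)$ and their upper entries change by $0$ or $r$. The powers of $\zeta$ with integral polynomial exponents are unchanged. The factor $\vartheta(k)^{-1}$ in \eqref{eq:poch} changes sign at each negative crossing which is a jump. The exponent of $x$ changes by a fixed multiple of $r$. Hence $\Sigma_\zeta(x)=\epsilon'x^{rd'}\ADO_\zeta(x)$, where the sign $\epsilon'$ and the integer $d'$ do not depend on $r$. For $r=1$ we have $\Sigma_1=\epsilon x^d$ and $\ADO_1=1$, so $\epsilon'=\epsilon$ and $d'=d$. Now use \eqref{eq:D}.
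\end{proof}

\subsection{The Generating Function}\label{sec:gen}
It is convenient to allow general coefficients. Let $\zeta$ be a primitive $r$-th root of unity. A \emph{weight} is a family $\chi=(\chi_{\nu,\varepsilon})_{\nu,\varepsilon=\pm1}$ of complex functions on the odd integers such that
\[
\chi_{\nu,\varepsilon}(m+2r)=\eta^\nu\chi_{\nu,\varepsilon}(m).
\]
From now on we abbreviate $\mu=m/2r$. Define
\begin{equation}\label{eq:h}
\begin{gathered}
h_m(t)=\sum_kh_{m,k}t^k\coloneqq g_m(\zeta e^{-t/r^2})\sum_{\nu,\varepsilon}\chi_{\nu,\varepsilon}(m)\exp\Bigl(-\frac{(2\varepsilon m+p_N)t}{4pr^2}\Bigr),\\
S_\chi(t)\coloneqq\sum_mh_m(t)e^{-at\mu^2},\qquad G_k(u)\coloneqq\sum_mh_{m,k}e^{-\mu u}.
\end{gathered}
\end{equation}
Put $E(x)=D(\eta x)D(\eta^{-1}x)$, so that $\cP_\eta$ is the zero set of $E(e^{-u})$. The second estimate below is a Gevrey bound, of the kind studied at $q=1$ in \cite{GL}.

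\begin{prop}\label{prop:est}
There are constants $C_0$ and $A$, independent of $p$ and $s$, with the following property. For every weight with $|\chi|\leq1$,
\begin{equation}\label{eq:E1}
|h_m(t)|\leq A\exp\bigl(C_0|\mu|+C_0|t|\mu^2\bigr)\qquad(t\in\bbC).
\end{equation}
The series $G_k(u)$ converges absolutely for $\Re u>C_0$, extends meromorphically to $\bbC$ with poles in $\cP_\eta$, and satisfies
\begin{equation}\label{eq:E2}
|G_k(u)|\leq A\,C_0^k\,k!\,\frac{e^{\Re u}}{|E(e^{-u})|^{2k+1}}\qquad(\Re u\geq0).
\end{equation}
\end{prop}

\begin{proof}
We have $g_m=f_{(m-1)/2}-f_{(m+1)/2}$ with $f_{-1}=0$, and also $|m|\geq1$ and $p_N\leq p$. So \eqref{eq:E1} follows from Proposition~\ref{prop:roots}(1). Cauchy's estimate on the circle of radius $k/(C_0\mu^2)$ gives
\begin{equation}\label{eq:hmk}
|h_{m,k}|\leq Ae^{C_0|\mu|}(eC_0\mu^2/k)^k,
\end{equation}
where the last factor is $1$ for $k=0$. This proves the convergence.

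Put $z=e^{-u/2r}$. The number $h_{m,k}$ is a sum of products of three factors: the coefficient of $t^{k-j}$ in $g_m(\zeta e^{-t/r^2})$, a polynomial in $m$ of degree at most $j$, and some $\chi_{\nu,\varepsilon}(m)$. Multiplication of the coefficient of $z^m$ by $m$ is the operator $z\,d/dz$. Multiplication of this coefficient by $\chi_{\nu,\varepsilon}(m)$ is an operator which intertwines multiplication by $z^{2r}$ with multiplication by $\eta^\nu z^{2r}$. Proposition~\ref{prop:roots}(2) therefore shows that
\[
\Pi_k(z)\coloneqq z\,E(z^{2r})^{2k+1}\sum_mh_{m,k}z^m
\]
is a polynomial of degree at most $Cr(k+1)$. This gives the meromorphic continuation.

Only the $h_{m,k}$ with $|\mu|\leq C(k+1)$ enter the coefficients of $\Pi_k$. There are at most $Cr(k+1)$ of them, and by \eqref{eq:hmk} each is at most $AC^kk!$. The absolute values of the coefficients of $E$ have sum at most $C$. Hence $|\Pi_k(z)|\leq AC^kk!$ for $|z|\leq1$. Enlarging $C_0$ gives \eqref{eq:E2}.
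\end{proof}

\begin{prop}\label{prop:gen}
Take $\zeta=\xi^2$ and $\chi_{\nu,\varepsilon}(m)=\frac\varepsilon2\Delta(\eta)\,c_{\omega,r}\,\cC_{\nu\ell(m,\varepsilon)}$. Then $\chi$ is a weight and $S_\chi(t)=\Zh_r(M,\omega;\tau)$. If $\Delta(\eta)\neq0$, then $G_0(0)=Z_r(M,\omega)$.
\end{prop}

The functions in \eqref{eq:Gk} are those of this weight.

\begin{proof}
The family $\chi$ is a weight because $\xi^{2r\alpha_1}=\eta$ on $I_\omega$. By \eqref{eq:Zr}, Definition~\ref{def:Zhat} and \eqref{eq:recip},
\[
\Zh_r(M,\omega;\tau)=\Delta(\eta)c_{\omega,r}\sum_\ell F_\ell(\zeta e^{-t/r^2})\,\cC_\ell\,e^{-Q(\ell)t/r^2},
\]
and this is $S_\chi(t)$ by \eqref{eq:Q}. Put $F(z)=(z-z^{-1})\ADO_\zeta(z^2)/\Delta(z^{2r})$. Proposition~\ref{prop:roots}(3) gives
\[
G_0(u)=\frac{\Delta(\eta)c_{\omega,r}}2\sum_{\alpha\in I_\omega}\xi^{\alpha^TB\alpha/2}\sum_{\nu=\pm1}(\xi^{\nu\alpha_N}-\xi^{-\nu\alpha_N})\,F(\xi^{\nu\alpha_1}e^{-u/2r}).
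\]
At $u=0$ every denominator equals $\Delta(\eta)$. The two values of $\nu$ contribute equally, by the symmetry of $\ADO_\zeta$. The result is the right side of \eqref{eq:surgery}.
\end{proof}

\subsection{Proof of the Integral Representation}\label{sec:int}

\begin{proof}[Proof of Theorem~\ref{thm:integral}]
We prove \eqref{eq:integral} and \eqref{eq:expansion} for $S_\chi$, for any $\zeta$ and any weight $\chi$, with $G_0(0)$ in place of $Z_r(M,\omega)$. This suffices by Proposition~\ref{prop:gen}. After scaling we may assume that $|\chi|\leq1$. Fix $c>C_0$ larger than $|\log|\lambda||$ for every root $\lambda$ of $\Delta$. Then $\cP_\eta$ lies to the left of the line $\Re u=c$. Set
\[
a_0\coloneqq\frac{eC_0+1+C_0^2/\rho}{\cos\theta}.
\]

By \eqref{eq:E1} and Cauchy's estimate on the circle of radius $e|t|$,
\[
\sum_{k>\rho/|t|}|h_{m,k}t^k|\leq2A\,e^{-\rho/|t|}\exp\bigl(C_0|\mu|+eC_0|t|\mu^2\bigr).
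\]
We have $|e^{-at\mu^2}|\leq e^{-a|t|\mu^2\cos\theta}$ and $C_0|\mu|-C_0^2|t|\mu^2/\rho\leq\rho/(4|t|)$. So for $a\geq a_0$, discarding the terms with $k>\rho/|t|$ from every $h_m$ changes $S_\chi(t)$ by at most
\[
2A\,e^{-3\rho/4|t|}\sum_me^{-|t|\mu^2}=O\bigl(e^{-\rho/2|t|}\bigr).
\]
In the remaining terms insert \eqref{eq:gauss} with $z=at$. The series $G_k$ converge absolutely and uniformly on $\Re u=c$, so we may sum over $m$ under the integral. This proves \eqref{eq:integral}.

The set $\cP_\eta$ is closed and discrete, lies in a vertical strip, and does not contain $0$. We can thus choose $\psi\in(\pi/4+\theta/2,\pi/2)$ such that no $u\in\cP_\eta$ has $\pi/4+\theta/2<|\arg u|\leq\psi$. Let $\Upsilon$ be the contour obtained from the line $\Re u=c$ by replacing the part between $c-ic\tan\psi$ and $c+ic\tan\psi$ with the two segments joining these points to $0$. Moving the contour in \eqref{eq:integral} to $\Upsilon$ produces exactly the residues in \eqref{eq:expansion}. It remains to expand the integral over $\Upsilon$.

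For $u\in\Upsilon\smallsetminus\{0\}$ we have $\psi\leq|\arg u|<\pi/2$. Since $2\psi-\theta>\pi/2$ and $\pi+\theta<3\pi/2$, there is $c_1>0$ such that
\begin{equation}\label{eq:descent}
\Re(u^2/t)\leq-c_1|u|^2/|t|\qquad(u\in\Upsilon,\ |\arg t|\leq\theta).
\end{equation}
The function $E(e^{-u})$ is $2\pi i$-periodic and has no zero on $\Upsilon$, so $|E(e^{-u})|\geq\delta$ on $\Upsilon$ for some $\delta=\delta(K,\eta,\theta)>0$. Put $\rho_0=\delta^2/(2C_0)$. By \eqref{eq:E2},
\[
|G_k(u)t^k|\leq Ae^c\delta^{-1}\,k!\,(C_0|t|/\delta^2)^k\qquad(u\in\Upsilon).
\]
For $k\leq\rho/|t|$, each of these bounds is at most half the previous one. Hence for every fixed $n$, uniformly on $\Upsilon$,
\begin{equation}\label{eq:tail}
G^\rho(u,t)=\sum_{k<n}G_k(u)t^k+O(t^n).
\end{equation}
By \eqref{eq:descent}, the error in \eqref{eq:tail} contributes $O(t^n)$ to the normalized integral.

Each $G_k$ is bounded on $\Upsilon$ and holomorphic at $0$. It therefore differs on $\Upsilon$ from its Taylor polynomial of degree $2n-1$ by $O(|u|^{2n})$, which again contributes $O(t^n)$. For a polynomial $\phi$ we may move the contour back to a vertical line, and differentiation of \eqref{eq:gauss} in $\mu$ gives
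\[
\frac1{i\sqrt{4\pi at}}\int_\Upsilon e^{u^2/4at}\phi(u)\,du=\sum_j\frac{(-at)^j}{j!}\phi^{(2j)}(0).
\]
Collecting powers of $t$ yields \eqref{eq:expansion}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, first part]
The set of roots of $\Delta$ is stable under inversion and complex conjugation. Hence $\cP_\eta=-\cP_\eta$ and
\begin{equation}\label{eq:kappaP}
\kappa(K,\eta)=\max_{u\in\cP_\eta}\Re(u^2).
\end{equation}
Suppose that $\Re(u^2)=0$ for some $u\in\cP_\eta$. Then $u\neq0$ and $\bar u=\pm iu$, and both $e^u$ and $e^{\pm iu}=e^{\bar u}$ are algebraic. This contradicts the Gelfond--Schneider theorem \cite{Bak}, by which $e^{\beta u}$ is transcendental whenever $u\neq0$, $e^u$ is algebraic, and $\beta$ is algebraic and not rational. So $\kappa(K,\eta)\neq0$.

If $\kappa(K,\eta)<0$, no point of $\cP_\eta$ has $|\arg u|\leq\pi/4$. Apply Theorem~\ref{thm:integral} with $\theta=0$ and $\rho=\rho_0$. The sum of residues is empty, and $a_0$ depends only on $K$ and $\eta$.
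\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:LZ}]
For $p=1$ we have $N=s$, $(\beta_v)=(1,2,\dots,2)$, $p_N=1$ and $d_B=-(s+1)/4$. Thus
\[
\Zh(M;q)=\sum_mg_m(q)\,q^{s(m^2-1)/4}(q^{m/2}-q^{-m/2}).
\]
Let $\zeta$ have order $r$, and fix a square root of $\zeta$. At $q=\zeta e^{-t/r^2}$ the series equals $e^{(s+1)t/4r^2}S_\chi(t)$, where $\chi_{\nu,\varepsilon}(m)=\frac\varepsilon2\zeta^{s(m^2-1)/4}\zeta^{\varepsilon m/2}$. This is a weight with $\eta=1$. By the proof of Theorem~\ref{thm:integral}, the required limit exists for $s\geq a_0(K,1)$. It is the value at $z=1$ of the rational function
\[
\frac12\sum_mg_m(\zeta)\,\zeta^{s(m^2-1)/4}\,\frac{\zeta^{m/2}-\zeta^{-m/2}}{\zeta^{1/2}-\zeta^{-1/2}}\,z^m .
\]
Since $m$ is odd, the coefficients are values at $\zeta$ of fixed elements of $\Q[q^{\pm1}]$. So the limit is a Galois equivariant function of $\zeta$. The same is true of the WRT invariant \cite{Hab}, and the two agree at $\zeta=\e(1/r)$ by Theorem~\ref{thm:main}(1).
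\end{proof}

\subsection{Exponential Growth}\label{sec:converse}
We must show that the residues in \eqref{eq:expansion} do not cancel. Every $G_k$ may contribute at the same exponential scale, so we argue indirectly, by a Laplace transform. Note that $G_0$ depends on $\zeta$ and $\chi$, but not otherwise on $s$.

\begin{prop}\label{prop:growth}
Fix $p$, $\zeta$ and a weight $\chi$. Suppose that $G_0$ has a pole at $u_0$ with $\Re u_0>0$. Let $|\varphi|<\pi/2$ and $0<\kappa'<\Re(e^{-i\varphi}u_0^2)$. Then for all sufficiently large $s$,
\[
\limsup_{t\to0,\ \arg t=\varphi}4a|t|\log|S_\chi(t)|\geq\kappa'.
\]
\end{prop}

\begin{proof}
We may assume that $|\chi|\leq1$. Since $\cP_\eta\neq\emptyset$ we have $d\geq1$. Hence $g_{-1}=0$, and only $\mu>0$ occurs in \eqref{eq:h}. The constants $A_j$ and $C_j$ below are independent of $s$ and $k$.

Put $T=1/(4at)$, so that $\arg T=-\varphi$, and define
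\[
\Phi(X)\coloneqq\int_0^{e^{-i\varphi}\infty}S_\chi(t)\,e^{-TX}\frac{dT}{\sqrt T},\qquad
\Phi_k(X)\coloneqq\sum_mh_{m,k}\int_0^{e^{-i\varphi}\infty}T^{-k}e^{-\mu^2/4T-TX}\frac{dT}{\sqrt T}.
\]
Set $C_1=8C_0/\cos\varphi$. By \eqref{eq:E1} and Cauchy's estimate on the circle of radius $1/(C_1|T|)$,
\[
\bigl|h_{m,k}T^{-k}e^{-\mu^2/4T}\bigr|\leq A\,C_1^k\exp\Bigl(C_0\mu-\frac{\mu^2\cos\varphi}{8|T|}\Bigr).
\]
Integrate this bound using \eqref{eq:laplace}, and sum over $m$. We obtain a large real number $X_*$, independent of $s$, such that on the disc $|X-X_*|\leq1$ all the sums and integrals converge absolutely, and
\begin{equation}\label{eq:Phi}
|\Phi_k|\leq A_1C_1^k,\qquad\Phi=\sum_k(4a)^{-k}\Phi_k\quad\text{if }4a>C_1 .
\end{equation}
Differentiating $k$ times and using \eqref{eq:laplace} again gives
\begin{equation}\label{eq:Phik}
\Phi_k^{(k)}(X)=(-1)^k\sqrt{\pi/X}\;G_k(\sqrt X).
\end{equation}

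Let $H$ be the half-plane $\Re(e^{-i\varphi}X)>\kappa'$. It contains $X_0=u_0^2$, we may assume that it contains $X_*$, and $\Re\sqrt X>0$ on it. Fix a path in $H$ which starts at $X_*$, avoids the squares of the points of $\cP_\eta$, and ends by running once around a small circle $O$ centered at $X_0$. By \eqref{eq:Phik}, each $\Phi_k$ continues analytically along this path. For $k\geq1$ the continuation is given by Taylor's formula
\[
\Phi_k(X)=\sum_{j<k}\frac{\Phi_k^{(j)}(X_*)}{j!}(X-X_*)^j+\int_{X_*}^X\frac{(X-X')^{k-1}}{(k-1)!}\,\Phi_k^{(k)}(X')\,dX'.
\]
By \eqref{eq:Phi}, the Taylor coefficients in the first sum are at most $A_1C_1^k$. In the integral, the factor $(k-1)!$ compensates the factor $k!$ in \eqref{eq:E2}. Therefore $|\Phi_k|\leq A_2C_2^k$ on discs of a fixed radius centered along the path. For large $a$, the series in \eqref{eq:Phi} thus gives the continuation of $\Phi$ along the path, and
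\begin{equation}\label{eq:close}
|\Phi-\Phi_0|\leq A_3/a\quad\text{on }O .
\end{equation}

Suppose that the assertion fails for such a value of $s$. Then the integral defining $\Phi$ converges, and is holomorphic, on all of $H$. So $\oint_O(X-X_0)^j\Phi\,dX=0$ for every $j\geq0$. On the other hand, $\Phi_0(X)=\sqrt{\pi/X}\,G_0(\sqrt X)$ has a pole at $X_0$, say of order $j+1$, and no other pole inside $O$. Hence $\oint_O(X-X_0)^j\Phi_0\,dX$ is a non-zero number independent of $s$. By \eqref{eq:close}, this bounds $s$.
\end{proof}

It remains to show that the Gauss sums in $G_0$ do not remove its poles. We do this by reducing modulo $r$.

\begin{lem}\label{lem:pole}
Let $p$ be odd, and assume either that $\eta=1$ or that $\eta^2$ is not a quotient of two roots of $\Delta$. Let $r$ be a prime which is sufficiently large in terms of $K$ and $p$. Then, up to non-zero scalar factors, the weights of Proposition~\ref{prop:gen} form a finite set as $s$ varies. For each of them, $G_0$ has a pole at every $u_0\in\cP_\eta$ with $\Re u_0\neq0$.
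\end{lem}

\begin{proof}
The hypothesis implies that $\Delta(\eta)\neq0$. We take $r\nmid2p$ and $\zeta=\xi^2$, and we read exponents of $\zeta$ lying in $\Z[1/2p]$ modulo $r$. We first claim that
\begin{equation}\label{eq:Cl}
\cC_\ell=\mathrm{const}\cdot y^\ell\,\zeta^{Q(\ell)}\qquad(\ell\in\ell(1,1)+2\Z^N),
\end{equation}
where the constant is non-zero and $y_1,\dots,y_N$ are $p$-th roots of unity with $y_v^{2r}=\e(\omega_v)$.

Suppose that $\omega$ is admissible. Then $B(\omega_v)_v\in2\Z^N$, so $\omega_v\in\frac2p\Z$. Choose $\alpha^0\in\frac{2r}p\Z^N$ congruent to $(\omega_v)_v$ modulo $2\Z^N$. Then $B\alpha^0\in2r\Z^N$. The summand of $\cC_\ell$ is $2r$-periodic, so we may write $\alpha=\alpha^0+2k$ with $k\in(\Z/r\Z)^N$. With $y_v=\xi^{\alpha^0_v}$, the sum $\cC_\ell$ becomes a non-zero constant times $y^\ell\sum_k\zeta^{k^TBk+k^T\ell}$. Completing the square modulo $r$ gives \eqref{eq:Cl}.

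If $\omega=0$, write $\alpha=rj+2k$ with $j\in(\Z/2\Z)^N$. This gives the same sum over $k$, with all $y_v=1$, multiplied by $\sum_j\e(rj^TBj/4+j^T\ell/2)$. The last sum depends only on $\ell$ modulo $2$. Its squared modulus is $2^N$, because $\det B$ is odd. This proves the claim.

By \eqref{eq:Q} and \eqref{eq:Cl}, the weight is a non-zero multiple of
\[
\chi_{\nu,\varepsilon}(m)=\varepsilon\,y_1^{\nu m}y_N^{\nu\varepsilon}\,\zeta^{(sm^2+2\varepsilon m)/4p},
\]
and there are only finitely many such weights. Write $G_0=R_++R_-$ according to the value of $\nu$, as functions of $z=e^{-u/2r}$. Let $z_0=e^{-u_0/2r}$. For some $\nu$, the number $\lambda=\eta^\nu z_0^{2r}$ is a root of $\Delta$, and $|\lambda|\neq1$. Replacing $y$ and $\eta$ by their inverses if necessary, we may assume that $\nu=1$. If $\eta=1$, then $\omega=0$ and $R_-=R_+$. Otherwise $\eta^{-2}\lambda$ is not a root of $\Delta$, so $R_-$ is regular at $z_0$. In both cases it suffices to show that $R_+$ has a pole at $z_0$.

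Put $x=z^2$. Up to a non-zero factor, $zR_+(z/y_1)$ equals
\[
U(x)\coloneqq\sum_mg_m(\zeta)\,w_m\,z^{m+1},\qquad w_m\coloneqq\zeta^{sm^2/4p}\bigl(y_N\zeta^{m/2p}-y_N^{-1}\zeta^{-m/2p}\bigr),
\]
where for $\omega=0$ we also divide $w_m$ by $\zeta^{1/2p}-\zeta^{-1/2p}$. We show that $U$ has a pole at every solution of $x^r=\lambda$, and in particular at $x=y_1^2z_0^2$. The $w_m$ lie in $\mathcal O=\Z[\e(1/pr)]$ and are $2r$-periodic. By Proposition~\ref{prop:roots}(2), it follows that $D(x^r)U(x)\in\mathcal O[x]$.

Let $\fp$ be a prime of $\mathcal O$ above $r$, so that $\zeta\equiv1$ modulo $\fp$. If $\omega=0$, then $w_m\equiv m$. Otherwise $w_m\equiv y_N-y_N^{-1}\not\equiv0$, since $y_N^2\neq1$ has order prime to $r$. By \eqref{eq:MMR}, the reduction of $U$ is respectively
\[
\Bigl(2x\frac d{dx}-1\Bigr)\frac{x-1}{\Delta(x)}\qquad\text{or}\qquad(y_N-y_N^{-1})\,\frac{x-1}{\Delta(x)}.
\]
Let $n_0$ be the number of distinct complex roots of $D$. For large $r$, the reduction of $D$ also has $n_0$ distinct roots. They differ from $0$ and $1$, and their multiplicities are less than $r$. So the reduction of $U$ has $n_0$ distinct poles in the algebraic closure of $\mathcal O/\fp$.

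Let $k_0=\Q(\e(1/p))$ and $k_1=k_0(\zeta)$, and let $\phi$ be the minimal polynomial of $\lambda$ over $k_0$. For large $r$, the field $k_0(\lambda)$ is unramified at $r$, while $k_1/k_0$ is totally ramified there. So $\phi$ remains irreducible over $k_1$. The number $\lambda$ is a unit of infinite order, and the unit group of $k_0(\lambda)$ is finitely generated. So for large $r$ it is not an $r$-th power in $k_0(\lambda)$, and $x^r-\lambda$ is irreducible over that field. It remains irreducible over $k_1(\lambda)$, whose degree over $k_0(\lambda)$ is prime to $r$. Hence $\phi(x^r)$ is irreducible over $k_1$.

Suppose that $U$ were regular at one solution of $x^r=\lambda$. It would then be regular at all roots of $\phi(x^r)$. Write $D=\phi^nD_1$ with $\phi\nmid D_1$. As $\phi$ is monic, we would get $D_1(x^r)U(x)\in\mathcal O[x]$. But $x\mapsto x^r$ is injective in characteristic $r$, so the reduction of $D_1(x^r)$ has fewer than $n_0$ distinct roots. This contradicts the count of poles above.
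\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, second part]
For $\tau\in i\R_+$ we have $4at=8\pi r^2s|\tau|/p$. By \eqref{eq:kappaP} there is $u_0\in\cP_\eta$ with $\Re u_0>0$ and $\Re(u_0^2)=\kappa(K,\eta)$. Let $r$ be as in Lemma~\ref{lem:pole}, and let $0<\kappa'<\kappa(K,\eta)$. Apply Proposition~\ref{prop:growth} with $\varphi=0$ to each of the finitely many weights in the lemma. It shows that the upper limit in \eqref{eq:growth} is at least $\kappa'$ for all large $s$.

Now let $\kappa''>\kappa(K,\eta)$. Take $\theta=0$ in \eqref{eq:expansion}, and write the residues as integrals over small circles on which $\Re u>0$ and $\Re(u^2)\leq\kappa''$. If $\rho$ is small enough, $G^\rho$ is bounded on these circles, by the argument for \eqref{eq:tail}. For large $s$ we conclude that $\Zh_r(M,\omega;\tau)=O(t^{-1/2}e^{\kappa''/4at})$. This proves \eqref{eq:growth}.
\end{proof}

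The claim about sectors in Remark~\ref{rem:scope} follows in the same way. A root of $\Delta$ off the unit circle gives a point $u_0\in\cP_\eta$ with $\Re u_0>0$. For $\varphi=\arg u_0$ we have $\Re(e^{-i\varphi}u_0^2)=|u_0|^2\cos\varphi>0$. By Lemma~\ref{lem:pole} and Proposition~\ref{prop:growth}, $\Zh_r(M,\omega;\tau)$ is then unbounded as $t\to0$ on the ray $\arg t=\varphi$, for each large prime $r$ and all large $s$.

\begin{proof}[Proof of Corollary~\ref{cor:hyp}]
The knots $4_1$ and $6_3$ are closures of homogeneous $3$-braids, so they are nice. They are hyperbolic, so $M$ is hyperbolic for large $s$ by Thurston's Dehn surgery theorem \cite{Thu}.

For $6_3$ we have $\Delta(x)=x^2-3x+5-3x^{-1}+x^{-2}$. Its roots are $e^{\pm\alpha\pm i\beta}$, where $\cosh\alpha=(\sqrt{13}+1)/4$ and $\cos\beta=(\sqrt{13}-1)/4$. Thus $0.54<\alpha<0.55$ and $0.86<\beta<0.87$. Both $\beta$ and $2\pi/3-\beta$ exceed $\alpha$, so $\kappa(6_3,\eta)<0$ whenever $\eta^3=1$.

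For $4_1$ the roots are $(3\pm\sqrt5)/2$, so
\[
\kappa(4_1,\eta)=\Bigl(\log\frac{3+\sqrt5}2\Bigr)^2-(\arg\eta)^2.
\]
Quotients of roots are positive real numbers, so the hypothesis of Theorem~\ref{thm:main}(2) on $\eta$ holds whenever $\eta$ has odd order. Finally, $2\pi/7<\log\frac{3+\sqrt5}2<2\pi/5$.
\end{proof}

\end{document}
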